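\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conv}[thm]{Convention}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Generic stretch factors]{Generic mapping classes and their stretch factors: algebraic degree and Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic mapping class of a closed surface of genus $g\ge2$ has a stretch factor of the largest possible degree, $6g-6$, and of the largest possible Galois group. The exceptions are exponentially rare in the balls of every Cayley graph, and also along random walks, with no moment condition. The same holds in the Torelli group for $g\ge3$. More generally, a finitely generated subgroup with one such element has this property unless it preserves a Teichm\"uller disk.

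\noindent{\bf MSC classes:} 20F67, 30F60, 57K20, 11R32, 60G50
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be an oriented surface of genus $g$ with $\mathsf p$ punctures, and assume that $\xi:=3g-3+\mathsf p\ge2$. The translation length of a pseudo-Anosov $f\in\Mod(\Sigma)$ on Teichm\"uller space is $\log\lambda(f)$, where $\lambda(f)$ is the stretch factor. Thurston showed that $\lambda(f)$ is an algebraic integer of degree at most $2\xi$. He also asserted, without proof, that the bound $6g-6$ is attained on closed surfaces \cite{Th}. This was confirmed by Strenner \cite{St}; see \cite{Mar} for the surrounding problems.

The size of the stretch factor of a random mapping class is well understood. Its logarithm satisfies a law of large numbers \cite{DH}, an exponential lower deviation bound and a central limit theorem \cite{C1}. In this article we determine its degree and its Galois group.

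We say that $f$ is of \emph{maximal type} if it is pseudo-Anosov and the minimal polynomial of $\lambda(f)$ is reciprocal, has degree $2\xi$, and has Galois group
\[
\mathsf W:=(\Z/2\Z)\wr\mathfrak S_\xi .
\]
This is the group of all permutations of the roots that commute with inversion. The trace field $\Q(\lambda+\lambda^{-1})$ then has degree $\xi$, and its Galois closure has group $\mathfrak S_\xi$.

\begin{conv}\label{conv}
Unless otherwise stated, $\Gamma$ is a subgroup of $\Mod(\Sigma)$ with at least one of the following properties:
\begin{itemize}
\item[(a)] the attracting points of its pseudo-Anosov elements are dense in Thurston's sphere $\PMF$;
\item[(b)] it contains an element of maximal type whose Teichm\"uller disk is not preserved by $\Gamma$.
\end{itemize}
\end{conv}

Property (a) holds for $\Mod(\Sigma)$, its subgroups of finite index and its infinite normal subgroups. Indeed, an infinite normal subgroup contains a pseudo-Anosov element \cite{Iv}, and $\Mod(\Sigma)$ acts minimally on $\PMF$. Property (b) makes the results below nearly optimal. A subgroup without it either has no element of maximal type or lies in a Veech group. We do not treat Veech groups.

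Our main result concerns the balls $B_S(n)$ of an arbitrary word metric.

\begin{theorem}\label{thm:A}
Let $\Gamma$ be as in Convention \ref{conv} and let $S$ be any finite generating set of $\Gamma$. There exists $K>0$ such that for each $n$,
\[
\frac{\#\{f\in B_S(n): f\text{ is not of maximal type}\}}{\#B_S(n)}\le Ke^{-n/K}.
\]
\end{theorem}

Farb conjectured that pseudo-Anosov elements are generic in word metric balls \cite{Fa}. Choi obtained an exponential rate for suitably chosen generating sets, as in \cite[Theorem E]{C1}, and later proved the conjecture for all generating sets \cite{C2,C3}. Ding and Yang recently obtained an exponential rate for all generating sets, in every finitely generated acylindrically hyperbolic group \cite{DY}. Theorem \ref{thm:A} contains the mapping class group case of their genericity theorem, and shows that Thurston's bound is attained generically.

The closest arithmetic result that we know is due to Hamenst\"adt \cite{Ha}. She counts periodic orbits of the Teichm\"uller flow by length, and proves that the typical trace field in a stratum of abelian differentials has the largest possible degree.

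We also treat random walks. Let $Z_n$ be a product of $n$ independent samples of a probability measure $\mu$.

\begin{theorem}\label{thm:B}
Let $\Gamma$ be as in Convention \ref{conv}, and suppose that $\supp\mu$ generates $\Gamma$ as a semigroup. There exists $K>0$ such that for each $n$,
\[
\Prob(Z_n\text{ is of maximal type})\ge1-Ke^{-n/K}.
\]
\end{theorem}

Maher \cite{Mah} and Rivin \cite{Ri} proved that $Z_n$ is typically pseudo-Anosov. Gadre and Maher showed that its axis typically lies in the principal stratum \cite{GaM}. Rivin \cite{Ri} and Kowalski \cite{Ko} determined the typical Galois group of the action on $H_1(\Sigma)$. That action does not see the stretch factor when the invariant foliations are non-orientable, and it is trivial on the Torelli group.

Since Theorem \ref{thm:B} does not require finite generation, it gives an existence statement.

\begin{corollary}\label{cor:C}
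Every infinite normal subgroup of $\Mod(\Sigma)$ contains elements of maximal type. In particular, for a closed surface, every term of the Johnson filtration contains a pseudo-Anosov element with stretch factor of degree $6g-6$.
\end{corollary}

For constructions with prescribed degree in the Torelli group, see Lanneau and Liechti \cite{LL}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} sets up projections to the translates of an axis and recalls period coordinates. In Section \ref{sec:linear} we construct a subsemigroup of $\Gamma$ with a Zariski dense symplectic representation in which stretch factors are eigenvalues.

In Section \ref{sec:sieve} we insert random blocks into an arbitrary product of elements of $\Gamma$. We show that the result is very likely conjugate into our semigroup, and then apply a sieve. Theorem \ref{thm:B} follows at once.

Section \ref{sec:count} shows that any such estimate for random blocks implies an estimate in every Cayley graph. This principle, Theorem \ref{thm:transfer}, holds for all finitely generated acylindrically hyperbolic groups and yields Theorem \ref{thm:A}.

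\section{Preliminaries}\label{sec:prelim}

\subsection{Projections and gates}\label{sub:proj}

In this subsection and the next, $\Gamma$ may be any non-virtually cyclic group that acts on a Gromov hyperbolic graph $\mathcal C$ with a WPD loxodromic element $\psi$. In the application, $\mathcal C$ is the curve graph and $\psi$ is pseudo-Anosov \cite{MM,BF}.

Let $E$ be the maximal virtually cyclic subgroup containing $\psi$, and fix a vertex $o$. An \emph{object} is a coset $Y\in\Gamma/E$ or a vertex of $\mathcal C$. When $x\in\Gamma$ is used as an object, it stands for $xo$.

For a coset $Y$ and objects $x,z\ne Y$, consider the diameter of the union of their closest point projections to $Yo$. These quantities satisfy the projection axioms of \cite{BBF}, with vertices regarded as one-point spaces; see also \cite[Section 4.5]{DGO}. By \cite[Theorem 4.1]{BBFS}, a uniformly bounded, equivariant modification produces functions $d_Y(x,z)$ and a constant $\theta$ satisfying (P0)--(P2) below. We write $x\equiv_Yx'$ if $d_Y(x,\cdot)=d_Y(x',\cdot)$.
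\begin{itemize}
\item[(P0)] $d_Y$ is symmetric, satisfies the triangle inequality, and $d_Y(x,x)\le\theta$.
\item[(P1)] If $Y,Z$ are cosets and $d_Z(Y,x)>\theta$, then $x\equiv_YZ$.
\item[(P2)] For given $x,z$, only finitely many $Y$ have $d_Y(x,z)>\theta$.
\end{itemize}
Since $\psi$ is loxodromic and $[E:\langle\psi\rangle]<\infty$, after increasing $\theta$ we also have:
\begin{itemize}
\item[(P3)] For $r\ge\theta$, the set $\{p\in Y:d_Y(x,p)\le r\}$ is nonempty and lies in a left translate of a finite subset of $E$ that depends only on $r$.
\end{itemize}

Suppose that $Y\ne Z$ and $d_Y(x,z),d_Z(x,z)>2\theta$. Write $Y<Z$ if $d_Y(x,Z)>\theta$. This is a total order on such cosets \cite[Section 2]{BBFS}, and two applications of (P1) give
\begin{equation}\label{eq:order}
Y<Z\quad\Longrightarrow\quad Y\equiv_Zx\ \text{ and }\ Z\equiv_Yz.
\end{equation}

A constant $K\ge10\theta$ will be fixed in the next subsection. A \emph{gate} of $(x,z)$ is a coset $Y$ with $d_Y(x,z)>K$. Let $N(x,z)$ be the number of gates, and put $N(x):=N(1,x)$.

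\begin{lem}\label{lem:gates}
Let $Y_1<\dots<Y_m$ be the gates of $(x,z)$, and put $Y_0=x$, $Y_{m+1}=z$. Let $y$ be any object.
\begin{enumerate}
\item For $i<j$, the gates of $(Y_i,Y_j)$ are $Y_{i+1}<\dots<Y_{j-1}$.
\item There is $j$ such that $y\equiv_{Y_i}z$ for $i<j$ and $y\equiv_{Y_i}x$ for $i>j+1$. In particular $Y_1,\dots,Y_{j-1}$ are the first gates of $(x,y)$, the cosets $Y_{j+2},\dots,Y_m$ are the last gates of $(y,z)$, and
\[
N(x,z)\le N(x,y)+N(y,z)+2.
\]
\item At most one coset $Y$ satisfies $d_Y(x,y)>2\theta$, $d_Y(x,z)>2\theta$ and $y\not\equiv_Yz$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) One inclusion follows from \eqref{eq:order}. Conversely, let $Z$ be a gate of $(x,Y_j)$ with $j\le m$. By (P1), $x\equiv_{Y_j}Z$. Hence $d_{Y_j}(Z,z)>\theta$ and $z\equiv_ZY_j$. So $Z$ is a gate of $(x,z)$ preceding $Y_j$. The same argument at the other end finishes the proof.

(2) If $y$ is one of the gates, use \eqref{eq:order}. Otherwise let $j$ be the largest index with $d_{Y_j}(x,y)>\theta$, or $0$ if there is none. For $i<j$ we have $d_{Y_j}(Y_i,y)>\theta$, so $y\equiv_{Y_i}Y_j\equiv_{Y_i}z$. If $j<m$, then $d_{Y_{j+1}}(y,z)>\theta$, and the symmetric argument applies to $i>j+1$. The remaining claims follow from (1).

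(3) If $Y<Z$ were two such cosets, \eqref{eq:order} would give $y\equiv_YZ\equiv_Yz$.
\end{proof}

\subsection{Admissible elements and blocks}\label{sub:blocks}

Fix a finite set $C\subseteq\Gamma\setminus E$ that contains three elements $e_1,e_2,e_3$ for which the cosets $e_iE$ are distinct and the cosets $e_i^{-1}E$ are distinct. For instance, take $e_i=\gamma\psi^i\gamma^{-1}$ with $\gamma\notin E$. By (P2) there is $K_0\ge\theta$ such that
\[
d_Y(x,z)\le K_0\qquad\text{for }x,z\in\{1,E\}\cup\{c^{\pm1},c^{\pm1}E:c\in C\}\text{ and }Y\ne x,z.
\]
Put $K:=10K_0$. We call $v\in\Gamma$ \emph{admissible} if $v\notin E$ and
\[
d_E(1,vE)\le3K_0,\qquad d_E(1,v^{-1}E)\le3K_0.
\]
Every element of $C$ is admissible. The next lemma is a form of Yang's extension lemma \cite{Ya}.

\begin{lem}\label{lem:guard}
For each $x\in\Gamma$ there are $c,c'\in C$ such that $cxc'$ is admissible.
\end{lem}

\begin{proof}
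Let $X_i=e_i^{-1}E$. Say that an object $Z$ \emph{obstructs} $X_i$ if $Z=X_i$ or $d_{X_i}(1,Z)>2K_0$. If this happens and $j\neq i$, then $Z\ne X_j$ and $Z\equiv_{X_j}X_i$ by (P1). So $Z$ obstructs at most one $X_i$. The same holds for the cosets $e_jE$.

Among the nine pairs $(i,j)$, at most three have $xe_jE$ obstructing $e_i^{-1}E$, and at most three have $x^{-1}e_i^{-1}E$ obstructing $e_jE$. For any other pair, $e_ixe_j$ is admissible.
\end{proof}

Fix a power $s$ of $\psi$ with $d_E(1,s)>10K$. A \emph{block of size} $T\ge0$ is an element
\[
w=sc_1sc_2\cdots sc_Ts\qquad(c_i\in C).
\]
It is a \emph{random block} if the $c_i$ are independent and uniform in $C$.

\begin{lem}\label{lem:chain}
Let $h=v_0sv_1s\cdots sv_r$, where $v_1,\dots,v_{r-1}$ are admissible and $d_E(1,v_0^{-1}),d_E(1,v_r)\le K$. Put $p_i=v_0sv_1\cdots sv_{i-1}$ and $Y_i=p_iE$. Then $Y_1<\dots<Y_r$ are gates of $(1,h)$, and
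\[
d_{Y_i}(1,p_i)\le K,\qquad d_{Y_i}(p_is,h)\le K.
\]
If $v_i\in C$ and $0<i<r$, then $Y_i$ and $Y_{i+1}$ are consecutive gates. The assumptions on $v_0$ and $v_r$ hold whenever these are admissible.
\end{lem}

\begin{proof}
Put $Y_0=1$ and $Y_{r+1}=h$. By equivariance, $d_{Y_i}(Y_{i-1},p_i)$ and $d_{Y_i}(p_is,Y_{i+1})$ are at most $K$. Hence $d_{Y_i}(Y_{i-1},Y_{i+1})>8K$. If $1\equiv_{Y_i}Y_{i-1}$, then (P1) gives $1\equiv_{Y_{i+1}}Y_i$. By induction $1\equiv_{Y_i}Y_{i-1}$ for all $i$, and similarly $h\equiv_{Y_i}Y_{i+1}$. This proves the first assertion.

The second follows from Lemma \ref{lem:gates}(1), because $N(E,cE)=0$ for $c\in C$. The third follows from $d_E(v,vE)\le K_0$ for $v\notin E$.
\end{proof}

\subsection{Quadratic differentials}\label{sub:qd}

Let $\mathcal Q$ be the space of nonzero integrable holomorphic quadratic differentials on marked Riemann surfaces of type $\Sigma$. Let $F^+(q)$ and $F^-(q)$ be the measured foliations $|\mathrm{Re}\sqrt q|$ and $|\mathrm{Im}\sqrt q|$. The \emph{principal stratum} $\mathcal Q_1$ is the open set of differentials with only simple zeros and with a pole at every puncture.

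Each $q\in\mathcal Q_1$ has a canonical branched double cover carrying a holomorphic form $\omega_q$ whose square is the pullback of $q$. The anti-invariant part $H_q$ of the first integral cohomology of this cover has rank $2\xi$, and the cup product is nondegenerate on it. The $H_q$ form a $\Mod(\Sigma)$-equivariant local system. Write $v^+(q),v^-(q)\in H_q\otimes\R$ for the real and imaginary parts of $[\omega_q]$. We use the following standard facts.

\begin{itemize}
\item[(Q1)] The map $(F^+,F^-)$ is an equivariant homeomorphism from $\mathcal Q$ onto the open set of jointly filling pairs of measured foliations \cite{GM}.
\item[(Q2)] In a local trivialization of $H$, the map $(v^+,v^-)$ is a local homeomorphism \cite{Ve}. The action of $\mathrm{GL}_2^+(\R)$ on differentials corresponds to its linear action on the pair $(v^+,v^-)$. In particular, rescaling $F^\pm$ rescales $v^\pm$.
\item[(Q3)] The stretch factor of a pseudo-Anosov map preserving oriented invariant foliations is a simple eigenvalue on first cohomology, larger in modulus than all others \cite[Theorem 5.3]{Mc}.
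\item[(Q4)] A pseudo-Anosov $f$ acts on $\PMF$ with uniform north--south dynamics, with attracting point $f^+$ and repelling point $f^-$. Two pseudo-Anosovs share both fixed points or neither. Curves that converge to the attracting point of $f$ in $\partial\mathcal C$ converge to $f^+$ in $\PMF$, by \cite{Kl} and unique ergodicity.
\end{itemize}

Outside $\mathcal Q_1$ the orientation cover has fewer branch points, and its anti-invariant cohomology has rank less than $2\xi$. So the differential of an element of maximal type lies in $\mathcal Q_1$.

\section{The first ingredient: a local linear representation}\label{sec:linear}

\subsection{The semigroup}

Choose $q_0\in\mathcal Q_1$. In case (a) of Convention \ref{conv} it is arbitrary. In case (b) it is a differential whose foliations represent $\psi^+$ and $\psi^-$, where $\psi$ is the given element of maximal type.

By (Q1) there are disjoint closed balls $U^\pm\subseteq\PMF$ around $[F^\pm(q_0)]$ such that every pair of foliations with classes in $U^+\times U^-$ comes from $\mathcal Q_1$. The set $\mathcal U$ of these differentials is contractible. So we may identify all $H_q$, $q\in\mathcal U$, with one lattice $H$. Consider the semigroup
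\[
\cS:=\{b\in\Gamma: bU^+\subseteq U^+,\ b^{-1}U^-\subseteq U^-\}.
\]
For $b\in\cS$, the set $\mathcal U\cap b^{-1}\mathcal U$ lies over $U^+\times b^{-1}U^-$, so it is nonempty and connected. Hence the isomorphism $H_q\to H_{bq}$ is given by the same element $M(b)\in\Sp(H)$ for all $q$ in this set. Evaluating over $U^+\times(bb')^{-1}U^-$ shows that $M(bb')=M(b)M(b')$.

\begin{lem}\label{lem:eigen}
An element $b\in\cS$ of infinite order is pseudo-Anosov, with $b^\pm\in U^\pm$. For $q$ over $(b^+,b^-)$, the vectors $v^\pm(q)$ are eigenvectors of $M(b)$ with eigenvalues $\lambda(b)^{\pm1}$. These eigenvalues are simple, and strictly largest and smallest in modulus.

In particular, if $b\in\cS$ and the characteristic polynomial of $M(b)$ is separable with Galois group $\mathsf W$, then $b$ is of maximal type.
\end{lem}

\begin{proof}
By Brouwer's theorem, $b$ fixes a point in each of $U^+$ and $U^-$. Let $q$ lie over this pair. Since $b$ preserves intersection numbers, $bF^\pm(q)=\lambda^{\pm1}F^\pm(q)$ for some $\lambda>0$. If $\lambda=1$, then $b$ fixes $q$ and has finite order. So $b$ is pseudo-Anosov. Its attracting point lies in $U^+$ because $bU^+\subseteq U^+$, and therefore $\lambda=\lambda(b)$.

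By (Q2), $M(b)v^\pm(q)=v^\pm(bq)=\lambda^{\pm1}v^\pm(q)$. The matrix $M(b)$ is induced by the lift of $b$ to the double cover of $q$, so (Q3) applies. Finally, a polynomial with Galois group $\mathsf W$ is irreducible and is not cyclotomic, which gives the last assertion.
\end{proof}

\begin{lem}\label{lem:NS}
Let $f,h\in\Gamma$ be pseudo-Anosov, with $f^+$ and $h^-$ in the interiors of $U^+$ and $U^-$, respectively. Let $\gamma\in\Gamma$ satisfy $\gamma h^+\ne f^-$. For large $n$, the element $b_n=f^n\gamma h^n$ is a pseudo-Anosov in $\cS$, and $(b_n^+,b_n^-)\to(f^+,h^-)$.
\end{lem}

\begin{proof}
By (Q4), $b_nU^+$ shrinks to $f^+$ and $b_n^{-1}U^-$ shrinks to $h^-$. So $b_n\in\cS$ for large $n$. It has infinite order since $b_nU^+\subsetneq U^+$. Now apply Lemma \ref{lem:eigen}.
\end{proof}

We fix a pseudo-Anosov $\psi\in\cS$ with $\psi^\pm$ in the interior of $U^\pm$. In case (a) it exists by Lemma \ref{lem:NS}. In case (b) we take a power of the given element. This power is still of maximal type: the stretch factor is larger in modulus than its other conjugates, so each of its powers generates the same field. We use this $\psi$ in Subsection \ref{sub:proj}. Then $E$ is the stabilizer of $\{\psi^+,\psi^-\}$, and $E\ne\Gamma$ in both cases.

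\subsection{Zariski density}

The representation $M$ is a relative of the Rauzy--Veech groups; see \cite{BDGGS} for their Zariski closures. Since we need subgroups, we argue directly. The use of a generic torus in case (b) follows Prasad and Rapinchuk \cite{PR}.

\begin{prop}\label{prop:dense}
$M(\cS)$ is Zariski dense in $\Sp(V)$, where $V=H\otimes\mathbb C$.
\end{prop}

\begin{proof}
The Zariski closure of $M(\cS)$ is a $\Q$-group of positive dimension. Let $\mathbf G$ be its identity component. Each $M(b)$ has a power in $\mathbf G$.

\emph{Case (a).} Consider the pairs $(v^+(q),v^-(q))$, where $q$ lies over the fixed points of a pseudo-Anosov $b\in\cS$. By Lemma \ref{lem:NS} these $q$ are dense in $\mathcal U$. By (Q2) the pairs are Zariski dense in $V\times V$. Moreover, $\lambda(b)^{-n}M(b)^n$ converges to a projection with image $\mathbb Cv^+$ and kernel $(v^-)^\perp$.

It follows that a $\mathbf G$-invariant subspace contains $v^+$ or lies in $(v^-)^\perp$, for each pair. By Zariski density it is $V$ or $0$. Thus $\mathbf G$ acts irreducibly and is reductive.

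The highest weight lines form a closed orbit $\mathcal O\subseteq\mathbb P(V)$ that spans $V$. Iterating a power of $M(b)$ on a point of $\mathcal O$ outside $(v^-)^\perp$ shows that $[v^+]\in\mathcal O$. Hence $\mathcal O=\mathbb P(V)$. So all squares $v^2$ lie in the irreducible submodule of $\mathrm{Sym}^2V$ generated by the square of a highest weight vector. As the squares span, $\mathrm{Sym}^2V\cong\mathfrak{sp}(V)$ is irreducible under $\mathbf G$. The Lie algebra of $\mathbf G$ is a nonzero submodule, so it is everything.

\emph{Case (b).} The centralizer $\mathbf T$ of $M(\psi)$ is a maximal $\Q$-torus. The Galois group acts on its characters through $\mathsf W$, hence irreducibly. So $\mathbf T$ has no nontrivial proper $\Q$-subtorus, and $\mathbf T\subseteq\mathbf G$. The set of roots of $\mathbf G$ is then $\mathsf W$-invariant. If it contains a short root, it contains all short roots, and their root groups generate $\Sp(V)$.

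Suppose that it contains no short root. Then $\mathbf G$ preserves each of the $\xi$ planes spanned by eigenvectors of $M(\psi)$ with mutually inverse eigenvalues. Let $\gamma\in\Gamma\setminus E$ and $b_n=\psi^n\gamma\psi^n$. By Lemma \ref{lem:NS}, we can choose $q_n\to q_0$ over the fixed points of $b_n$. By Lemma \ref{lem:eigen}, each of $v^\pm(q_n)$ lies in one of the planes. For large $n$ it is the plane spanned by $v^\pm(q_0)$.

By (Q2), $q_n\in\mathrm{GL}_2^+(\R)q_0$. So $b_n$ preserves the Teichm\"uller disk of $\psi$, and therefore so does $\gamma$. Since $\Gamma\setminus E$ generates $\Gamma$, this contradicts (b).
\end{proof}

\subsection{The choice of blocks}\label{sub:choice}

There is a finite set $F\subseteq\cS$ such that $M(F)$ generates a Zariski dense subgroup. Indeed, take $F$ with closure of maximal dimension. The identity component of this closure is nontrivial and normalized by $M(\cS)$, so it is $\Sp(V)$.

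Let $b\in\cS\setminus E$ be a pseudo-Anosov given by Lemma \ref{lem:NS}. A high power $c_0$ of $b$ satisfies $\psi^+\notin c_0U^+$. Then $\{c_0\}\cup c_0F$ is disjoint from $E$. From now on we take
\[
C:=\{e_1,e_2,e_3,c_0\}\cup c_0F.
\]

\begin{lem}\label{lem:intoS}
For all large $a$, we have $\psi^av\psi^a\in\cS$ for every admissible $v$.
\end{lem}

\begin{proof}
For a curve $\alpha$, let $\psi^{t(\alpha)}o$ be a point of $\langle\psi\rangle o$ closest to $\alpha$, chosen so that $t(\psi\alpha)=t(\alpha)+1$. Each of $|t(\alpha)|$ and $d_E(1,\alpha)$ is bounded in terms of the other. By (Q4) there is $t_0$ such that $\pm t(\alpha)\ge t_0$ implies $\alpha\in U^\pm$.

Let $\alpha\in U^+$ be a curve. Then $t(\psi^a\alpha)>a-t_0$. If $a$ is large, this gives $d_E(1,\psi^a\alpha)>3K_0+\theta$, and hence
\[
d_{vE}(E,v\psi^a\alpha)=d_E(v^{-1}E,\psi^a\alpha)>\theta.
\]
By (P1), $d_E(1,v\psi^a\alpha)=d_E(1,vE)\le3K_0$. So $|t(v\psi^a\alpha)|$ is bounded independently of $v$, $\alpha$ and $a$. For large $a$ we conclude that $\psi^av\psi^a\alpha\in U^+$.

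Curves are dense in $U^+$, so $\psi^av\psi^a$ maps $U^+$ into itself. The same argument applies to its inverse and $U^-$.
\end{proof}

Fix such an $a$, large enough that $s:=\psi^{2a}$ satisfies $d_E(1,s)>10K$. Blocks are formed with this $C$ and this $s$.

\section{The second ingredient: sieving with random blocks}\label{sec:sieve}

\subsection{The sieve}

Let $X_1,X_2,\dots$ be independent copies of $M(\psi^ac\psi^a)$, with $c$ uniform in $C$. The next lemma is the group sieve of \cite{Ri,Ko,LM}, with arbitrary matrices inserted between the steps.

\begin{lem}\label{lem:sieve}
There are $D,\kappa_0>0$ with the following property. For all $r$ and all $A_0,\dots,A_r\in\Sp(H)$, the characteristic polynomial of $X=A_0X_1A_1\cdots X_rA_r$ is separable with Galois group $\mathsf W$, except with probability at most $De^{-\kappa_0r}$.
\end{lem}

\begin{proof}
The possible values of $X_1^{-1}X_2$ generate a group $\Delta$ that contains a conjugate of $\langle M(F)\rangle$. So $\Delta$ is Zariski dense. We use two theorems about $\Delta$, for squarefree $m$ whose prime factors all exceed some $p_0$. By strong approximation \cite{MVW}, $\Delta$ surjects onto $\Sp(H/mH)=\prod_{p\mid m}\Sp_{2\xi}(\mathbb F_p)$. By \cite[Theorem 1]{SV}, the resulting Cayley graphs form a family of expanders.

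Let $P$ be the averaging operator of $X_1$ on functions of mean zero on $\Sp(H/mH)$. The averaging operator of $X_1^{-1}X_2$ is positive and has norm $\|P\|^2$. Hence $\|P\|\le\rho<1$, uniformly in $m$. Translations by the $A_i$ are unitary, so
\begin{equation}\label{eq:equi}
|\mathbb E\,\phi(X)|\le\rho^r\|\phi\|_{\ell^2}\qquad\text{for every $\phi$ of mean zero.}
\end{equation}

Fix a conjugacy class $\sigma$ of $\mathsf W$. Let $\Omega_p\subseteq\Sp_{2\xi}(\mathbb F_p)$ consist of the matrices with distinct eigenvalues on which Frobenius acts by an element of $\sigma$. The density $\alpha_p$ of $\Omega_p$ tends to $\#\sigma/\#\mathsf W$ as $p\to\infty$; see \cite[Section 4]{JKZ}. After increasing $p_0$, we have $\alpha_p\ge\alpha>0$.

Let $\Pi$ be the set of primes in $(p_0,x]$, and put $e=\dim\Sp(V)$. Apply \eqref{eq:equi} with $m=pp'$ to the cross terms in the second moment of $\sum_{p\in\Pi}(1_{\Omega_p}(X)-\alpha_p)$. This gives
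\[
\Prob\big(X\bmod p\notin\Omega_p\text{ for all }p\in\Pi\big)\le\alpha^{-2}\Big(\frac1{\#\Pi}+x^e\rho^r\Big).
\]
For $x=\rho^{-r/(2e)}$, the right side decays exponentially in $r$.

Outside these finitely many events, the polynomial is separable and its Galois group is a subgroup of $\mathsf W$ that meets every conjugacy class. By Jordan's lemma it equals $\mathsf W$.
\end{proof}

\subsection{Absorbing arbitrary elements}

In the pivoting technique of Gou\"ezel \cite{Go} and Choi \cite{C1}, random Schottky letters are used to prevent cancellation. Long blocks allow a short version of this idea, which also deals with cancellation between the two ends of a word.

\begin{prop}\label{prop:block}
Let $\mathcal B\subseteq\Gamma$ be the set of elements that are not of maximal type. There are $\kappa,T_0>0$ such that
\begin{equation}\label{eq:block}
\Prob(x_0w_1x_1\cdots w_kx_k\in\mathcal B)\le e^{-\kappa Tk}
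\end{equation}
for all $T\ge T_0$, $k\ge1$ and $x_0,\dots,x_k\in\Gamma$, where the $w_i$ are independent random blocks of size $T$.
\end{prop}

\begin{proof}
Up to conjugacy, the product is a cyclic word $sv_1sv_2\cdots sv_{k(T+1)}$. Among the letters $v_i$, there are $kT$ random ones, which we call \emph{hidden}. The other $k$ letters, namely $x_1,\dots,x_{k-1}$ and $x_kx_0$, are \emph{revealed}. A \emph{defect} is a revealed letter that is not admissible.

As long as there is a defect, and for at most $\lfloor kT/4\rfloor$ rounds, do the following. Choose a defect, and let $c,c'$ be the nearest hidden letters on its two sides. Reveal them, and merge the subword from $c$ to $c'$ into a single revealed letter.

The part between $c$ and $c'$ was already known. So by Lemma \ref{lem:guard}, the new letter is admissible with conditional probability at least $(\#C)^{-2}$. In that event the number of defects drops, and it never increases. By Chernoff's bound, when $T$ is large all defects disappear, except with probability at most $e^{-\kappa_1Tk}$ for a constant $\kappa_1>0$.

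Condition on a history in which the defects disappear. At least $kT/2$ letters are still hidden, and they are independent and uniform in $C$. The product is conjugate to $b=\prod_i\psi^av_i\psi^a$, taken over the final letters. Every factor lies in $\cS$ by Lemma \ref{lem:intoS}. So $M(b)$ has the form in Lemma \ref{lem:sieve}, with $r\ge kT/2$.

By Lemma \ref{lem:eigen}, the total failure probability is at most $e^{-\kappa_1Tk}+De^{-\kappa_0Tk/2}$. This implies \eqref{eq:block} for large $T$.
\end{proof}

\subsection{Random walks}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $l_0\ge1$ with $1\in\supp\mu^{*l_0}$, and $T\ge T_0$ with $l_0e^{-\kappa T}\le1/2$. Each block lies in $\supp\mu^{*l}$ for all large $l$ in some residue class modulo $l_0$. So for some $l$, a random block of size $T$ lies in $\supp\mu^{*l}$ with probability at least $1/l_0$. Let $\nu$ be its law conditioned on this event, and write $\mu^{*l}=\alpha\nu+(1-\alpha)\nu'$ with $0<\alpha<1$ and $\nu'$ a probability measure.

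Divide the walk into groups of $l$ steps and sample each group from this mixture. The number $k$ of groups drawn from $\nu$ is binomial. Condition on their positions and on all other steps. By Proposition \ref{prop:block}, $Z_n\in\mathcal B$ with conditional probability at most $(l_0e^{-\kappa T})^k\le2^{-k}$. Therefore
\[
\Prob(Z_n\in\mathcal B)\le(1-\alpha/2)^{\lfloor n/l\rfloor}.\qedhere
\]
\end{proof}

Corollary \ref{cor:C} follows by taking $\mu$ with full support on the normal subgroup.

\section{Counting problem}\label{sec:count}

We return to the general setting of Subsections \ref{sub:proj} and \ref{sub:blocks}. Theorem \ref{thm:A} follows from Proposition \ref{prop:block} and the next result.

\begin{thm}\label{thm:transfer}
Let $\Gamma$ be finitely generated, and let $\mathcal B\subseteq\Gamma$ be any subset that satisfies the conclusion of Proposition \ref{prop:block}. For every finite generating set $S$, the proportion of $B_S(n)$ that lies in $\mathcal B$ decays exponentially.
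\end{thm}

We will show that a typical geodesic word passes close to linearly many blocks, and then resample those blocks.

Write $|\cdot|$ for word length and $B(n)=B_S(n)$. Distances and geodesics in this section are those of the Cayley graph. Put
\[
\omega=\lim_n\tfrac1n\log\#B(n)>0,\qquad \beta=\log\#B(1),\qquad L=|s|+\max_{c\in C}|c|.
\]
Then $e^{\omega n}\le\#B(n)\le e^{\omega n+o(n)}$ and $\#B(n+r)\le e^{\beta r}\#B(n)$. A sequence of subsets of $B(n)$ is \emph{negligible} if its proportion decays exponentially.

The letter $D$ denotes constants that depend only on the group, the action, $S$, $C$ and $s$. Its value may change from line to line. For example, Lemma \ref{lem:gates}(2) gives $N(x)\le D|x|$.

\subsection{Occurrences and gluing}

Sort the blocks of size $T$ by word length and by the dyadic size of their probability. There are at most $D(T+1)^2$ classes. Let $W_T\subseteq\Gamma$ be a class of largest total probability. Its elements have a common length $\ell_T\le L(T+1)$, and
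\begin{equation}\label{eq:dom}
\text{uniform measure on }W_T\ \le\ D(T+1)^2\cdot(\text{law of a random block}).
\end{equation}
Note that $W_0=\{s\}$.

A \emph{$T$-occurrence} for $(x,z)$ is a pair $(p,w)\in\Gamma\times W_T$ such that
\[
d_{pE}(x,p)\le K\qquad\text{and}\qquad d_{pwE}(pw,z)\le K.
\]
By Lemma \ref{lem:chain}, it occupies $T+1$ consecutive gates of $(x,z)$, from $pE$ to $pwE$. Let $O_T(x,z)$ be the number of gates at which a $T$-occurrence begins, and put $O_T(x):=O_T(1,x)$.

Both $\Phi=O_T$ and $\Phi=N-O_T$ satisfy
\begin{equation}\label{eq:sub}
\Phi(x,z)\le\Phi(x,y)+\Phi(y,z)+T+2.
\end{equation}
To see this, take $j$ as in Lemma \ref{lem:gates}(2). For $i<j-T$, an occurrence for $(x,z)$ begins at $Y_i$ if and only if one for $(x,y)$ does. For $i>j+1$, the same holds with $(y,z)$. Only $T+2$ indices remain.

\begin{lem}\label{lem:glue}
Let $T,n,m\ge0$ and $k\ge1$. The number of tuples $(x_0,\dots,x_k)$ in $\Gamma$ with $\sum|x_i|+k\ell_T\le n$ and $\sum O_T(x_i)\le m$ is at most
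\[
\Big(\frac{D(T+1+m/k)}{\#W_T}\Big)^k\,\#B(n).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:guard}, choose admissible elements $v_i=c_ix_ic_i'$. For any $w_1,\dots,w_k\in W_T$, form $h=v_0w_1v_1\cdots w_kv_k$. Then $|h|\le n+Dk$, and $O_T(h)\le m+D(T+1)k$ by \eqref{eq:sub}. By Lemma \ref{lem:chain}, each $w_i$ gives a $T$-occurrence for $(1,h)$.

The $x_i$ and $w_i$ are determined by $h$, the letters $c_i,c_i'$, and these $k$ occurrences. Given $h$, their first gates can be chosen in at most $\binom{O_T(h)}k\le(eO_T(h)/k)^k$ ways. The first gate of an occurrence determines its last gate. By (P3), there are then at most $D$ choices for the occurrence itself.
\end{proof}

We will often cut an element at its gates. Let $Y_1<\dots<Y_m$ be the gates of $(1,h)$. Take any $q_j\in Y_j$, and put $q_0=1$, $q_{m+1}=h$. Since $N(q_j,Y_j)=0$, Lemma \ref{lem:gates} gives
\begin{equation}\label{eq:between}
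N(q_i,q_j)\le j-i+3\qquad(i<j).
\end{equation}
Suppose that $h=x_0\cdots x_r$ with $r\ge1$, and that the $r$ proper partial products lie in distinct gates, in increasing order. Then $\sum N(x_i)\le N(h)+7r$. Applying \eqref{eq:sub} to $N-O_T$, we obtain
\begin{equation}\label{eq:cut}
\sum_iO_T(x_i)\le O_T(h)+r(T+9).
\end{equation}

\subsection{Elements with few gates}

A path that stays far from a collection of gates needs a long time to cross them. The following form of this fact is related to Sisto's geometric separation \cite{Si} and its use in \cite{C3}.

\begin{lem}\label{lem:slow}
For each $A\ge1$ there is $R=R(A)$ with the following property. Let $x_0,\dots,x_m\in\Gamma$ satisfy $|x_i^{-1}x_{i+1}|\le A$. Let $P$ be the set of $p\in\Gamma$ for which there is an index $j$ such that
\[
d_{pE}(x_j,p)\le K,\qquad d_{pE}(x_0,x_j)>K,
\]
and $x_0,\dots,x_j$ are all farther than $R$ from $p$. Then $\#P\le Dm$, where $D$ does not depend on $A$.
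\end{lem}

\begin{proof}
By (P2) and (P3), only finitely many $q\in\Gamma$ satisfy both $d_{qE}(1,q)\le K+2\theta$ and $d_{qE}(1,u)>\theta$ for some $u\in B(A)$. Let $R$ bound their lengths.

Let $p\in P$ and $Y=pE$. Let $i<j$ be the last index with $d_Y(x_i,x_j)>2\theta$. Then $x_i\not\equiv_Yx_{i+1}$ and $d_Y(x_{i+1},p)\le K+2\theta$. The choice of $R$ forces $d_Y(x_i,x_{i+1})\le\theta$. So $d_Y(x_0,x_i)$ and $d_Y(x_0,x_{i+1})$ both exceed $K-3\theta>2\theta$.

By Lemma \ref{lem:gates}(3), the index $i$ determines $Y$. By (P3), it determines $p$ up to $D$ choices.
\end{proof}

The next growth gap is in the spirit of \cite{DY}. We prove the form that we need.

\begin{prop}\label{prop:poor}
There are $\eta>0$ and $0<\zeta<\omega$ such that for all $n$,
\[
\#\{x:|x|=n,\ N(x)\le\eta n\}\le De^{(\omega-\zeta)n}.
\]
\end{prop}

\begin{proof}
Let $A$ be a large integer and $\eta=1/A$. Put $R=R(A)+|s|$ and $\Lambda=A\cdot\#B(3R)$. Assume that $n\ge\Lambda$, and put $k=\lfloor n/\Lambda\rfloor$.

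For each $x$ being counted, fix a geodesic $\gamma$ from $1$ to $x$. Choose integers $t_i\in((i-1)\Lambda,i\Lambda]$ for $1\le i\le k$. Put $t_0=0$, $t_{k+1}=n$ and $z_i=\gamma(t_i)$. We claim that
\begin{equation}\label{eq:claim}
\sum_iO_0(z_i,z_{i+1})\le D\eta n,
\end{equation}
with $D$ independent of $A$.

Sample $\gamma$ at the times $t_i$ and at the multiples of $A$. This gives at most $D\eta n$ steps. Let $(p,s)$ be an occurrence for $(z_i,z_{i+1})$, and put $Y=pE$. Then $d_Y(z_i,z_{i+1})>8K$. We count the pairs $(i,p)$ in three groups.

First, suppose that $\gamma[t_i,t_{i+1}]$ stays farther than $R$ from $p$. Lemma \ref{lem:slow}, applied to each reversed piece, bounds the number of such pairs by $D\eta n$.

Second, suppose that $p$ is within $3R$ of $z_i$ or $z_{i+1}$. There are at most $2(k+1)\#B(3R)\le4\eta n$ such pairs.

In the remaining case, $\gamma$ comes within $R$ of $p$ at a time in $(t_i+2R,t_{i+1}-2R)$. Since $\gamma$ is a geodesic, it is farther than $R$ from $p$ at all times outside $(t_i,t_{i+1})$. In particular, $p$ determines $i$. If $d_Y(1,z_i)>K$, Lemma \ref{lem:slow} applies to $\gamma$ and $p$. If $d_Y(z_{i+1},x)>K$, it applies to the reverse of $\gamma$ and $ps$. Otherwise $Y$ is a gate of $(1,x)$ and $d_Y(1,p)\le2K$, which allows at most $DN(x)$ elements $p$. This proves \eqref{eq:claim}.

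The tuple $(z_i^{-1}z_{i+1})_i$ determines $x$ and the times $t_i$. Hence Lemma \ref{lem:glue}, with $T=0$, gives
\[
\Lambda^k\cdot\#\{x:|x|=n,\ N(x)\le\eta n\}\le(D\eta\Lambda)^k\,\#B(n).
\]
Now choose $A$ so that $D\eta\le1/2$.
\end{proof}

Fix these $\eta$ and $\zeta$. Call $x$ \emph{poor} if $N(x)\le\eta|x|$. A geodesic segment is poor if the element that it spells is poor.

\begin{lem}\label{lem:windows}
There is $A_0$ such that the following set is negligible for each $0<\delta<1/2$: the set of $h\in B(n)$ for which some geodesic from $1$ to $h$ contains non-overlapping poor segments, each of length at least $A_0\log(1/\delta)$, of total length at least $\delta n$.
\end{lem}

\begin{proof}
Put $\Lambda=A_0\log(1/\delta)$. Write $h=x_0v_1x_1\cdots v_kx_k$, where the $v_i$ are the poor segments. Let $m\ge\delta n$ be their total length, so that $k\le m/\Lambda$.

Fix $k$ and $m$. By Proposition \ref{prop:poor}, there are at most $\binom mkD^ke^{(\omega-\zeta)m}$ choices for the $v_i$. By Lemma \ref{lem:glue} with $T=0$, there are at most $(Dn/k)^k\#B(n-m)$ choices for the $x_i$. The logarithm of the product is at most
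\[
\omega n-\zeta m+\frac{2m}\Lambda\log\frac{D\Lambda}\delta+o(n).
\]
If $A_0$ is large, this is at most $\omega n-\zeta\delta n/2+o(n)$ for each $\delta$. Finally, there are at most $n^2$ pairs $(k,m)$.
\end{proof}

\subsection{How a geodesic follows its gates}

Let $h\ne1$, let $Y_1<\dots<Y_m$ be the gates of $(1,h)$, and let $\gamma$ be a geodesic from $1$ to $h$. Choose $p_j\in Y_j$ with $d_{Y_j}(1,p_j)\le\theta$, and put $p_0=1$, $p_{m+1}=h$.

Given $R$, an integer $t$ is a \emph{contact time} if $\gamma(t)$ is within $R$ of some $p_j$. Choose such an index $j(t)$, with $j(0)=0$ and $j(|h|)=m+1$. Two consecutive contact times $t<t'$ form a \emph{jump} of size $|j(t)-j(t')|$.

\begin{lem}\label{lem:jump}
For each $A\ge\max\{1,2/\eta\}$ there are $R$ and $J$, independent of $h$, such that for each jump of size $\Delta\ge J$, the segment $\gamma[t,t']$ is poor and has length at least $A\Delta$.
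\end{lem}

\begin{proof}
Let $A'$ be a large integer and put $R=R(A')$. Let $j<j'$ be the two indices of the jump, and put $\ell=t'-t$. Extend $\gamma[t,t']$ to a path from $p_{j'}$ to $p_j$ of length at most $\ell+2R$.

Let $j+2\le i\le j'-2$. If $j\ge1$, then $d_{Y_{j+1}}(p_j,Y_i)>K-K_0>\theta$, so $p_j\equiv_{Y_i}Y_{j+1}\equiv_{Y_i}1$. The relation $p_j\equiv_{Y_i}1$ is trivial if $j=0$. Similarly $p_{j'}\equiv_{Y_i}h$. Therefore
\[
d_{Y_i}(p_j,p_i)\le\theta\qquad\text{and}\qquad d_{Y_i}(p_{j'},p_j)>K.
\]
The path stays farther than $R$ from $p_i$, unless $p_i$ is within $2R$ of $\gamma(t)$ or $\gamma(t')$. Lemma \ref{lem:slow} now gives
\[
\Delta-3-2\#B(2R)\le D\Big(\frac{\ell+2R}{A'}+1\Big).
\]
Take $A'\ge4DA$, and then take $J$ large. It follows that $\ell\ge A\Delta$. By \eqref{eq:between}, for large $J$ we also have
\[
N(\gamma(t),\gamma(t'))\le\Delta+D(R+1)\le2\Delta\le\eta\ell.\qedhere
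\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}}

We choose the parameters in the following order. Put
\[
\epsilon=\min\Big\{\frac14,\frac{\kappa}{16\beta L}\Big\},\qquad
A=\max\Big\{1,\frac2\eta,\frac{2A_0\beta L}\epsilon\Big\},
\]
and take $R$ and $J$ from Lemma \ref{lem:jump}. Let $T\ge T_0$ be large compared with all of these, and put $\delta=e^{-2\beta LT}$. Finally, let $n$ tend to infinity.

Call a jump \emph{long} if its size is at least $\epsilon T$. A long jump spans a poor segment of length at least $A\epsilon T\ge A_0\log(1/\delta)$. We discard $B(n/2)$, the poor elements, and the set in Lemma \ref{lem:windows}. All three are negligible. Each remaining $h\in B(n)$ has $m\ge\eta n/2$ gates, and its long jumps have total size at most $\delta n$.

Call $j\in\{1,\dots,m\}$ \emph{clear} if it does not lie in the closed interval between the two indices of any long jump. At most $2\delta n$ indices are not clear. Let $t_j$ be the first contact time whose index is at least $j$. Then $t_j$ is nondecreasing in $j$, and
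\begin{equation}\label{eq:clear}
j\le j(t_j)<j+\epsilon T\qquad\text{if $j$ is clear.}
\end{equation}

\medskip
\noindent\emph{Step 1. The remaining $h$ with $O_T(h)\le8\delta n$ form a negligible set.}

By \eqref{eq:clear}, the indices $j(t_j)$ take at least $\eta n/(4T)$ values in $\{1,\dots,m\}$, and larger values occur at later times. Choose any $k=\lceil\delta n\rceil$ of these values, and cut $h$ at the corresponding points $p_{j(t_j)}$. This gives a factorization $h=x_0\cdots x_k$ with
\[
\sum|x_i|\le n+2Rk,\qquad\sum O_T(x_i)\le(T+17)k,
\]
where the second bound comes from \eqref{eq:cut}.

Different choices give different tuples, so each $h$ yields at least $(\eta/(8T\delta))^k$ of them. By Lemma \ref{lem:glue}, the number of such $h$ is at most
\[
\big(DT^2\delta\,e^{\beta(2R+L(T+1))}\big)^k\,\#B(n).
\]
Since $\delta=e^{-2\beta LT}$ and $T$ is large, this is at most $2^{-k}\#B(n)$.

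\medskip
\noindent\emph{Step 2. The remaining $h\in\mathcal B$ with $O_T(h)>8\delta n$ form a negligible set.}

For an index $j$ at which a $T$-occurrence begins, put $j'=j+T-\lceil\epsilon T\rceil$. For at least $O_T(h)/2$ of these indices, both $j$ and $j'$ are clear. Among them we can greedily select
\[
k=\Big\lceil\frac{O_T(h)}{2(T+1)}\Big\rceil\ge\frac{\delta n}T
\]
occurrences that occupy disjoint sets of gates. They give a factorization
\[
h=x_0w_1x_1\cdots w_kx_k,\qquad w_i\in W_T.
\]

Let $(q,w)$ be a selected occurrence, beginning at $Y_j$. By Lemma \ref{lem:chain} and (P3), for $0\le i\le T$ the point $p_{j+i}$ is within $D$ of $qsc_1\cdots sc_i$. Since $T$ is large, \eqref{eq:clear} shows that $\gamma(t_j)$ is within $2L\epsilon T$ of $q$, and that $\gamma(t_{j'})$ is within $2L\epsilon T$ of $qw$. These $2k$ times occur in order along $\gamma$. Using also \eqref{eq:cut} and $O_T(h)\le2(T+1)k$, we get
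\[
\sum|x_i|+k\ell_T\le n+8L\epsilon Tk,\qquad\sum O_T(x_i)\le DTk.
\]

Fix $k$. By Lemma \ref{lem:glue}, the number of tuples $(x_0,\dots,x_k)$ satisfying these bounds is at most
\[
\Big(\frac{DT\,e^{8\beta L\epsilon T}}{\#W_T}\Big)^k\,\#B(n).
\]
For each tuple, \eqref{eq:block} and \eqref{eq:dom} show that at most $(DT^2e^{-\kappa T}\#W_T)^k$ choices of $w_1,\dots,w_k$ give a product in $\mathcal B$. Since $8\beta L\epsilon\le\kappa/2$ and $T$ is large, the number of elements $h$ under consideration is at most
\[
\sum_{k\ge\delta n/T}\big(DT^3e^{-\kappa T/2}\big)^k\,\#B(n)\le2^{1-\delta n/T}\,\#B(n).
\]
This completes the proofs of Theorem \ref{thm:transfer} and Theorem \ref{thm:A}. \qed

\end{document}
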